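\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand\tr{\operatorname{tr}}
\newcommand\sech{\operatorname{sech}}
\newcommand\diag{\operatorname{diag}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand\re{\mathrm{e}}
\newcommand\ri{\mathrm{i}}
\newcommand\bR{\mathbb R}
\newcommand\bT{\mathbb T}
\newcommand\fK{\mathfrak K}
\newcommand\fS{\mathfrak S}
\newcommand\fW{\mathfrak W}
\newcommand\sE{\mathscr E}
\newcommand\sK{\mathscr K}
\newcommand\sP{\mathscr P}
\newcommand\sT{\mathscr T}
\newcommand\sV{\mathscr V}
\newcommand\sW{\mathscr W}
\newcommand\mA{\mathbf A}
\newcommand\mE{\mathbf E}
\newcommand\mF{\mathbf F}
\newcommand\mH{\mathbf H}
\newcommand\mJ{\mathbf J}
\newcommand\mT{\mathbf T}
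\newcommand\mV{\mathbf V}
\newcommand\bs{\mathbf s}
\newcommand\bu{\mathbf u}
\newcommand\one{\mathbf 1}
\newcommand\la{\lambda}
\newcommand\ga{\gamma}
\newcommand\eps{\varepsilon}
\newcommand\ph{\varphi}
\newcommand\op{\mathrm{op}}
\newcommand\wt{\mathrm{wt}}

\begin{document}

\title[Sharp exponents and uniform stability]{Sharp exponents and uniform
stability in the inverse spectral problem for Dirac operators with bounded
spectral data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two-sided bounds on the spectral data of a Dirac system, with no
decay condition and no bound on the potential, make the inverse spectral
mapping analytic and Lipschitz continuous from the uniform norm into $L_p$, and
we find the critical value of~$p$. The same method gives the exact exponent in
the Steklov problem for weights $1\le w\le T$ on the circle: the largest
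possible uniform norm of the $n$th orthonormal polynomial is
$n^{1/2-\beta/\pi+o(1)}$, where $\tan\beta-\beta=\pi/(T-1)$.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to determine how well a Dirac operator can be
recovered from spectral data that are known only up to a uniformly small error.
We work with the AKNS expressions
\[
  \ell_Q:=\begin{pmatrix}0&-1\\1&0\end{pmatrix}\frac{d}{dx}+Q(x),\qquad
  Q=\begin{pmatrix}q_3&q_1\\q_1&-q_3\end{pmatrix},\qquad x\in[0,1],
\]
with real $q_1$ and $q_3$. The solution of the inverse spectral problem for
$\ell_Q$ goes back to Krein~\cite{Kr} and to Gasymov and Levitan; see
\cite{AHM,De06,SSR} for modern accounts.

A stability estimate is called uniform if its constant depends only on bounds
for the data. Savchuk and Shkalikov~\cite{SS} obtained such estimates for
Sturm--Liouville operators. Hryniv~\cite{Hr} proved that $Q\in L_2$ depends
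analytically and Lipschitz continuously on the eigenvalues $\la_n$ and the
norming constants $\alpha_n$, provided that $(\la_n-\pi n)$ and $(\alpha_n-1)$
stay in a ball of $\ell_2$, the $\la_n$ are uniformly separated, and the
$\alpha_n$ are bounded below. Higher-order operators were treated
in~\cite{Bon}. On the half-line, Bessonov and Gubkin~\cite{BG} found a
two-sided estimate in weighted norms, with a weight that depends on
$\|Q\|_{L_2}$.

All these results need square summable errors or a similar condition. If
every eigenvalue is measured with the same accuracy, the error is small only in
$\ell_\infty$, and the measured data in general correspond to no integrable
potential. However, the convolution operator $S$ in Krein's equation remains
bounded and positive definite. Such data define a canonical system of
Paley--Wiener type \cite{BR,MP,MPZ}, whose Hamiltonian $H$ is the natural
substitute for~$Q$. For even spectral measures, Bessonov~\cite{Be} proved that
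$H=\diag(h,1/h)$ with a Muckenhoupt weight $h\in A_2$; hence $H\in L_p$ for
some $p>1$. To our knowledge, neither the best $p$ nor a Lipschitz estimate in
$L_p$ was known in this class.

Our main result (Theorem~\ref{thm:main}) gives both. If $m\le S\le M$ and
$T=M/m$, then $S\mapsto H$ is analytic and Lipschitz continuous from the
operator norm into $L_p$ for $p<1/\ga_\op$, and it is unbounded for
$p>1/\ga_\op$. If the spectral measure has a density between $m$ and $M$, the
same is true with a smaller exponent $\ga_\wt$. Here
\begin{equation}\label{eq:gamma}
  \ga_\op(T)=\frac2\pi\arcsin\frac{T-1}{T+1},\qquad
  \ga_\wt(T)=1-\frac{2\beta}{\pi},
\end{equation}
and $\beta\in(0,\pi/2)$ is the root of the equation
\begin{equation}\label{eq:beta}
  \tan\beta-\beta=\frac{\pi}{T-1}.
\end{equation}
The statement has the same form as Astala's theorem~\cite{As} on the optimal
integrability of quasiconformal gradients; the proof is unrelated.

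The discrete version of this question is the Steklov problem. Steklov
conjectured that orthonormal polynomials $\ph_n$ are uniformly bounded when the
weight is bounded below. Rakhmanov~\cite{Ra} disproved this, and Aptekarev,
Denisov, and Tulyakov~\cite{ADT} showed that the extremal growth is
$n^{1/2}$. For weights bounded on both sides, $1\le w\le T$, the polynomials
can still be unbounded~\cite{Am}. An argument of Nazarov bounds them in $L_p$
for some $p>2$, and Denisov~\cite{De18} constructed examples with power growth;
see \cite{DR,AAD} for extensions to unbounded weights. The exponents in these
upper and lower bounds do not match. We prove (Theorem~\ref{thm:poly}) that
\[
  \sup_{1\le w\le T}\|\ph_n\|_{L_\infty}=n^{\frac12-\frac\beta\pi+o(1)},
\]
and that $2\pi/(\pi-2\beta)$ is the critical exponent for boundedness in
$L_p$. Note that $\beta\sim(3\pi/T)^{1/3}$ as $T\to\infty$. As $T\to1$, we have
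$\ga_\wt\sim\frac4{\pi^2}\cdot\frac{T-1}2$, where $4/\pi^2$ is the factor
familiar from the Lebesgue constants.

The key step is a sharp bound on the position of the Weyl function inside its
Weyl disc. It confines the diagonal Green functions to a sector of opening
about $\pi\ga$, after which the classical estimates for conjugate functions
apply. The bound comes from an extremal problem in the spirit of Markov's
moment problem~\cite{KN}. We show that an extremal weight is a function of the
phase of its own orthogonal polynomial, and this makes the problem explicitly
solvable.

Section~\ref{sec:pre} contains the definitions and the main results. The
extremal problem is solved in Section~\ref{sec:ext} and applied to polynomials
in Section~\ref{sec:growth}. Stability is established in
Section~\ref{sec:stab} and sharpness in Section~\ref{sec:sharp}. The appendix
recalls the asymptotics of determinants of Hilbert matrices.

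\emph{Notations.} We write $\omega$ for the normalized Lebesgue measure on the
unit circle $\bT$, $d\omega_z=(1-|z|^2)|\zeta-z|^{-2}d\omega(\zeta)$ for the
harmonic measure, and $\sP_n$ for the polynomials of degree at most~$n$. The
function or vector identically equal to one is denoted by~$\one$. Constants
$C$, and those implicit in $\lesssim$ and $\asymp$, depend only on $m$, $M$ (or
$T$) and~$p$.

\section{Preliminaries and main results}\label{sec:pre}

\subsection{Spectral data}
Let $\bs(\cdot,\la)$ solve $\ell_Q\bu=\la\bu$ with
$\bu(0)=(0,1)^{\mathrm t}$. Let $\la_n$ be the eigenvalues for the boundary
conditions $u_1(0)=u_1(1)=0$, and let $\alpha_n=\|\bs(\cdot,\la_n)\|^{-2}$. The
spectral measure $\varrho=\sum\alpha_n\delta_{\la_n}$ enters Krein's equation
through the operator $S$ in $L_2(0,1)$ defined by
\begin{equation}\label{eq:S}
  (Sf,f)=\int_\bR\Bigl|\int_0^1f(t)\re^{2\ri\la t}\,dt\Bigr|^2d\varrho(\la).
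\end{equation}
The spectral measure of any extension of $\ell_Q$ to the half-line gives the
same~$S$. For $Q=0$, and for $d\varrho=d\la/\pi$, we get $S=I$.

A bounded operator in $L_2(0,1)$ is a \emph{convolution operator} if its
sesquilinear form does not change when both arguments are translated by the
same amount within $[0,1]$. For $0<m<M$ we consider two convex sets of data:
\begin{itemize}
\item $\fS(m,M)$ consists of the self-adjoint convolution operators with
  $m\le S\le M$ and carries the operator norm;
\item $\fW(m,M)$ consists of the functions $w$ on $\bR$ with $m\le w\le M$ and
  carries the $L_\infty$-norm; each $w$ defines an operator $S\in\fS(m,M)$
  by~\eqref{eq:S} with $d\varrho=w\,d\la/\pi$.
\end{itemize}

Put $\sV f(x)=\int_0^xf$ and
\begin{equation}\label{eq:g}
  g_S:=2X\one-(X\one,\one)\one,\qquad X:=\sV S+S\sV^*.
\end{equation}
Let $S_x$ be the compression of $S$ to $L_2(0,x)$. We define a real symmetric
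$2\times2$ matrix $K(x)$ by
\begin{equation}\label{eq:K}
  (K(x)\xi,\xi)=(S_x^{-1}g,g)_{L_2(0,x)},\qquad
  g=\xi_1\one+\ri\xi_2g_S,\quad\xi\in\bR^2 .
\end{equation}
The function $K$ is nondecreasing, and $H:=K'$ is the \emph{Hamiltonian}
recovered from~$S$. If $S$ comes from a potential $Q\in L_2$, then
\begin{equation}\label{eq:HU}
  H=U^{\mathrm t}U,
\end{equation}
where $U$ is a real fundamental matrix of $\ell_Q\bu=0$ with first column
$\bs(\cdot,0)$ and $\det U=1$; see Subsection~\ref{ss:krein}. Thus $H$
determines~$Q$. For example, if $q_3=0$, then $H=\diag(h,1/h)$ with the
impedance $h=\exp(2\int_0^xq_1)$.

\subsection{Main results}
We call a mapping on one of the two sets of data \emph{analytic} if it has a
bounded holomorphic extension to a complex $\delta$-neighbourhood of that set
for some $\delta>0$.

\begin{theorem}\label{thm:main}
Let $T=M/m$, and let $(\fK,\ga)$ be either $(\fS(m,M),\ga_\op(T))$ or
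$(\fW(m,M),\ga_\wt(T))$.
\begin{itemize}
\item[(a)] For all data in $\fK$, the function $K$ is absolutely continuous,
  $\det H=1$ a.e., and $|\{x: H_{11}(x)>\Lambda\}|\le C\Lambda^{-1/\ga}$ for all
  $\Lambda>0$.
\item[(b)] For $1\le p<1/\ga$, the inverse spectral mapping
  $\fK\to L_p(0,1)$ that sends the data to $H$ is analytic and Lipschitz
  continuous.
\item[(c)] For $p>1/\ga$, the norms $\|H_{11}\|_{L_p}$ are unbounded on~$\fK$.
\end{itemize}
\end{theorem}

Both sets are invariant under translations of the spectral measure. Hence (a)
also bounds $|\bs(\cdot,\la)|^2$ in weak $L_{1/\ga}$, uniformly in $\la\in\bR$.

\begin{corollary}\label{cor:seq}
Suppose that the data $(\la_n,\alpha_n)$ and $(\tilde\la_n,\tilde\alpha_n)$
generate operators in $\fS(m,M)$. Then, for $1\le p<1/\ga_\op(M/m)$,
\[
  \|H-\tilde H\|_{L_p}\le
  C\sup_n\bigl(|\la_n-\tilde\la_n|+|\log(\alpha_n/\tilde\alpha_n)|\bigr).
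\]
\end{corollary}

By Kadec's theorem \cite[Ch.~1]{Yo}, the corollary applies to all data with
$|\la_n-\pi n|\le\delta<\pi/4$ and $0<a\le\alpha_n\le b$; one can take
$m=a(\cos\delta-\sin\delta)^2$ and $M=b(2-\cos\delta+\sin\delta)^2$. It also
applies to the sets of data considered in~\cite{Hr}. On those sets it
complements the theorem of \cite{Hr}, since both norms here are weaker.

Next, let $\mu$ be a finite positive measure on $\bT$ with infinite support. We
write $\ph_n$ for its orthonormal polynomials, $c_j=\int\zeta^{-j}d\mu$ for its
moments, and $\mT_n=(c_{j-k})_{j,k=0}^n$. Let $\sT_n(T)$ be the set of $\mu$
with $1\le\mT_n\le T$, and let $\sW(T)\subset\sT_n(T)$ be the set of measures
$w\,d\omega$ with $1\le w\le T$.

\begin{theorem}\label{thm:poly}
Let $T>1$, $n\ge1$, and let $(\sK,\ga)$ be either $(\sT_n(T),\ga_\op(T))$ or
$(\sW(T),\ga_\wt(T))$. Then, for every $\mu\in\sK$,
\begin{itemize}
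\item[(a)] $\|\ph_n\|_{L_\infty(\bT)}\le Cn^{\ga/2}$;
\item[(b)] $\|\ph_n\|_{L_p(\bT)}\le C$ if $1\le p<2/\ga$;
\item[(c)] $\#\{k\le n:|\ph_k(\zeta)|^2>\Lambda\}\le Cn\Lambda^{-1/\ga}$ for all
  $\zeta\in\bT$ and $\Lambda>0$.
\end{itemize}
Moreover,
\begin{itemize}
\item[(d)] $\sup_{\mu\in\sK}|\ph_n(1)|=n^{\ga/2+o(1)}$ as $n\to\infty$, and
  {\rm(b)} fails for every $p>2/\ga$.
\end{itemize}
\end{theorem}

We do not decide whether the strong $L_p$-bounds hold at the critical exponents
themselves, nor whether the term $o(1)$ in (d) can be dropped.

\subsection{Solution of the inverse problem via the Krein equation}
\label{ss:krein}
Formulae \eqref{eq:K}--\eqref{eq:HU} are classical, see \cite{Kr,De06,SSR}. They
serve only to interpret $H$, and we recall briefly where they come from. Let
$S$ be the identity plus the convolution with a continuous kernel~$A$. Then
$g_S=1+2\int_0^xA+\ri c$ with a real constant~$c$. For $g$ as in~\eqref{eq:K},
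put $y(x)=(S_x^{-1}g)(x)$. Differentiation in $x$ gives
\[
  \frac{d}{dx}(S_x^{-1}g,g)=|y|^2,\qquad y'=-\Gamma\bar y,\qquad
  \Gamma(x):=(S_x^{-1}A)(x).
\]
Krein's reconstruction formula reads $\Gamma=-(q_1-\ri q_3)$. The equation for
$y=u_2-\ri u_1$ is therefore $\ell_Q\bu=0$, which gives~\eqref{eq:HU}. The case
$Q\in L_2$ follows by continuity.

\section{An extremal problem}\label{sec:ext}

We use the following standard facts \cite[Ch.~1]{Si}. Put
$\ph_k^*(z)=z^k\overline{\ph_k(1/\bar z)}$. The polynomial $\ph_k^*$ has no
zeros in the closed unit disc and is orthogonal to $\zeta,\dots,\zeta^k$. With
the Verblunsky coefficients $\tau_k$ and $\rho_k=(1-|\tau_k|^2)^{1/2}$, we have
\begin{equation}\label{eq:rec}
  \rho_k\ph_{k+1}=z\ph_k-\bar\tau_k\ph_k^*,\qquad
  \rho_k\ph^*_{k+1}=\ph_k^*-\tau_kz\ph_k .
\end{equation}
By the Bernstein--Szeg\H o theorem, the weight $|\ph_k|^{-2}$ has the moments
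$c_j$ for $|j|\le k$. The Christoffel--Darboux formula states that
\[
  R_k(z):=(1-|z|^2)\sum_{j<k}|\ph_j(z)|^2
  =|\ph_k^*|^2-|\ph_k|^2=|\ph_{k-1}^*|^2-|z\ph_{k-1}|^2 .
\]
If $\ph_j$ is identified with its vector of coefficients, then
\begin{equation}\label{eq:gram}
  \sum_{j<k}|(g,\ph_j)|^2=(\mT_{k-1}^{-1}g,g),\qquad g\in\mathbb C^k .
\end{equation}
In particular, for $\mu\in\sT_n(T)$, $k\le n+1$, and $|z|<1$,
\begin{equation}\label{eq:R}
  T^{-1}(1-|z|^{2k})\le R_k(z)\le1 .
\end{equation}

Fix $n\ge1$ and write $\ph=\ph_n$. The function $B:=\zeta\ph/\ph^*$ is a
Blaschke product. We call a real function $w\in L_2(\bT)$, possibly of variable
sign, an \emph{extension} of $\mT_n$ if it has the moments $c_j$ for $|j|\le n$.
Then
\[
  w=|\ph|^{-2}+2\Re(\zeta^{n+1}f)
\]
with $f$ in the Hardy space $H^2$. In the unit disc we define
\begin{equation}\label{eq:eta}
  \eta_w:=(1-|B|^2)\ph^{*2}f-\overline B .
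\end{equation}
For positive $w$, the number $|\eta_w(z)|$ is the distance from the Weyl
function to the centre of the Weyl disc, divided by its radius. This
interpretation will not be needed.

Fix $z$ with $|z|<1$ and put $b=B(z)$, $\eps=|z|^{n+1}$, and $\eta=\eta_w(z)$.
For $p\in\sP_{n+1}$ let $p^\sharp(\zeta)=\zeta^{n+1}\overline{p(1/\bar\zeta)}$.
Introduce
\[
  P=\frac{\ph^*-\bar b\zeta\ph}{\sqrt{1-|b|^2}},\qquad
  P^\sharp=\frac{\zeta\ph-b\ph^*}{\sqrt{1-|b|^2}},\qquad
  Z=\int|P|^{-2}d\omega_z .
\]
The polynomial $P$ has no zeros in the closed disc, $P^\sharp(z)=0$, and
$|P(z)|^2=R:=R_{n+1}(z)$. By subharmonicity, $Z\ge1/R$. Finally, set
\[
  \sE_w(c):=\inf\Bigl\{\int|p|^2w\,d\omega_z:\
  p\in\sP_{n+1},\ p(z)=p^\sharp(z)=c\Bigr\}.
\]
The identities in the next lemma are a form of Khrushchev's formula~\cite{Kh}.

\begin{lemma}\label{lem:id}
For every extension $w$, we have
\begin{gather}
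  \int|P|^2w\,d\omega_z=1,\qquad
  \int P\overline{P^\sharp}\,w\,d\omega_z=\eta,\label{eq:id1}\\
  \Bigl|\int w\,d\omega_z-Z\Bigr|\le2\eps|\eta|Z .\label{eq:id2}
\end{gather}
The infimum $\sE_w(c)$ is attained at $aP+\bar aP^\sharp$ with $a=c/P(z)$, and
it equals $2|a|^2+2\Re(a^2\eta)$. In particular, the extreme values of $\sE_w$
on $|c|=1$ are $2(1\pm|\eta|)/R$, and they are taken at some points $c$ and
$\ri c$.
\end{lemma}

\begin{proof}
On $\bT$ we have $B|\ph|^{-2}=\zeta^{n+1}/\ph^{*2}$ and
\[
  |P|^{-2}=|\ph|^{-2}\Bigl(1+2\Re\frac{\bar bB}{1-\bar bB}\Bigr).
\]
Therefore
\[
  w=|P|^{-2}+2\Re(\zeta^{n+1}f_1),\qquad
  f_1:=f-\frac{\bar b}{\ph^{*2}(1-\bar bB)}\in H^2,
\]
and $P(z)^2f_1(z)=\eta$. The mean value property gives~\eqref{eq:id2}. The
Blaschke product $u=P^\sharp/P$ vanishes at $z$, and
$|P|^2w=1+2\Re(uP^2f_1)$. Integrating this against $d\omega_z$ and against
$\bar u\,d\omega_z$, we get~\eqref{eq:id1}.

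The polynomials with $p(z)=p^\sharp(z)=0$ are
$p=(\zeta-z)(1-\bar z\zeta)r$ with $r\in\sP_{n-1}$. On $\bT$ they satisfy
$p\,d\omega_z=(1-|z|^2)\zeta r\,d\omega$. Hence they are orthogonal to $\ph^*$
and $\zeta\ph$ with respect to $w\,d\omega_z$. Moreover,
\[
  \int|p|^2w\,d\omega_z=(1-|z|^2)\int|(1-\bar z\zeta)r|^2d\mu\ge0 .
\]
This identifies the minimizer, and \eqref{eq:id1} gives the minimum.
\end{proof}

\begin{lemma}\label{lem:wt}
If $d\mu=w\,d\omega$ with $1\le w\le T$, and $|z|^{n+1}\le1/4$, then
\[
  |\eta_w(z)|\le\cos\beta+4|z|^{n+1}.
\]
\end{lemma}

\begin{proof}
Write $\vartheta=|\eta_w(z)|$. Since $\sE_w(c)>0$ for $c\ne0$, we have
$\vartheta<1$, and
\[
  \Theta:=\frac{1+\vartheta}{1-\vartheta}
  =\max_{|c|=1}\frac{\sE_w(c)}{\sE_w(\ri c)} .
\]
The quantity $\sE_w(c)$ depends smoothly on the positive definite matrix
$(\int\zeta^{j-k}w\,d\omega_z)_{j,k=0}^{n+1}$, and the set of weights is
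weak-$*$ compact. Thus the ratio attains its maximum over all pairs $(w,c)$. It
suffices to prove the lemma for a maximizing pair, to which $\ph$, $P$, and $Z$
now refer.

Let $p_1$ and $p_2$ be the minimizers for $c$ and $\ri c$, and put
$u=(\bar a/a)P^\sharp/P$ with $a=c/P(z)$. On $\bT$,
\[
  |p_1|^2=2|aP|^2(1+\Re u),\qquad |p_2|^2=2|aP|^2(1-\Re u),
\]
and by Lemma~\ref{lem:id},
\begin{equation}\label{eq:1-th}
  \int(1-\Re u)|P|^2w\,d\omega_z=1-\vartheta .
\end{equation}
Replace $w$ by $w+s(w'-w)$, where $1\le w'\le T$ and $s\downarrow0$. The change
of the minimizers affects the minima only at order $s^2$. Maximality therefore
gives
\[
  \int(w'-w)\bigl(|p_1|^2-\Theta|p_2|^2\bigr)\,d\omega_z\le0 .
\]
It follows that $w=T$ a.e.\ where $\Re u>\vartheta$, and $w=1$ a.e.\ where
$\Re u<\vartheta$. The remaining set is finite. Hence
\[
  w=W\circ u
\]
for a function $W$ on $\bT$ with values in $\{1,T\}$.

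We compute the images of two measures under $u$. As $u$ is a Blaschke product
with $u(z)=0$, the image of $\omega_z$ is $\omega$ (L\"owner's lemma). Next,
$u|P|^{-2}$ is a unimodular constant times $\zeta^{n+1}/P^2$. Thus
$\int u^j|P|^{-2}d\omega_z$ vanishes for $j\ge2$ and has modulus
$\eps/R\le\eps Z$ for $j=1$. The image of $|P|^{-2}d\omega_z$ therefore has a
density not exceeding $(1+2\eps)Z$.

Put $v=(1-\Re\zeta)W\ge0$. By the Cauchy--Schwarz inequality
and~\eqref{eq:1-th},
\begin{align*}
  \Bigl(\int v\,d\omega\Bigr)^2
  &\le\int(v\circ u)|P|^2d\omega_z\int(v\circ u)|P|^{-2}d\omega_z\\
  &\le(1-\vartheta)(1+2\eps)Z\int v\,d\omega .
\end{align*}
By \eqref{eq:id2}, $(1-2\eps)Z\le\int w\,d\omega_z=\int W\,d\omega$. Hence
\[
  1-\vartheta\ge(1-4\eps)
  \Bigl(1-\frac{\int W\Re\zeta\,d\omega}{\int W\,d\omega}\Bigr).
\]
The last fraction is at most $\cos\beta$. Indeed, $1\le W\le T$ and
\eqref{eq:beta} give
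\[
  \pi\int W(\Re\zeta-\cos\beta)\,d\omega
  \le(T-1)(\sin\beta-\beta\cos\beta)-\pi\cos\beta=0 .
\]
The proof is complete.
\end{proof}

Taking $z=0$ in Lemma~\ref{lem:wt} and in \eqref{eq:id1}, we find that
$|\tau_n|\le\cos\beta$ for all weights in $\sW(T)$.

\begin{lemma}\label{lem:op}
If the spectrum of $\mT_n$ lies in $(1,T)$, then there is an extension $w$ such
that
\[
  |\eta_w(z)|\le\frac{T-1}{T+1}+4|z|^{n+1}
  \qquad\text{whenever }|z|^{n+1}\le1/4 .
\]
\end{lemma}

\begin{proof}
The Toeplitz matrices $\mT_n-1$ and $T-\mT_n$ are positive definite, so they
have positive Bernstein--Szeg\H o extensions. This gives extensions $w_1\ge1$
and $w_2\le T$ of $\mT_n$.

For the constant weight $1$ we have $|\eta|=\eps$ and $R=1-\eps^2$, so that
$2/(1+\eps)\le\sE_1(c)\le2/(1-\eps)$ for $|c|=1$. Clearly,
$\sE_{w_1}\ge\sE_1$ and $\sE_{w_2}\le T\sE_1$. By Lemma~\ref{lem:id},
\[
  |\eta_{w_1}(z)|\le1-\frac R{1+\eps},\qquad
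  |\eta_{w_2}(z)|\le\frac{TR}{1-\eps}-1 .
\]
Take $w=(Tw_1+w_2)/(T+1)$. Since $\eta_w$ is affine in $w$ and $R\le1$,
\[
  |\eta_w(z)|\le\frac{T-1}{T+1}+\frac{TR}{T+1}\cdot\frac{2\eps}{1-\eps^2}
  \le\frac{T-1}{T+1}+4\eps .\qedhere
\]
\end{proof}

\section{Growth of orthogonal polynomials}\label{sec:growth}

Let $\mu\in\sK$. Put $\kappa=(T-1)/(T+1)$ if $\sK=\sT_n(T)$, and
$\kappa=\cos\beta$ if $\sK=\sW(T)$. In both cases
\[
  \kappa=\sin(\pi\ga/2).
\]
All estimates for the polynomials in this section survive limits of the
matrices $\mT_n$. In the first case we may thus assume that the spectrum of
$\mT_n$ lies in $(1,T)$. Fix an integer $N\ge1$ with
$4\re^{-N}\le(1-\kappa)/2$.

Take the extension $w$ of Lemma~\ref{lem:wt} or Lemma~\ref{lem:op}, and define
the analytic functions
\[
  G_\pm:=(1\mp B)\mp\ph^{*2}f\,(1\mp B)^2 .
\]
Eliminating $f$ by means of \eqref{eq:eta}, we get
\[
  G_\pm=\frac{|1\mp B|^2\mp\eta_w\,(1\mp B)^2}{1-|B|^2}.
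\]
Thus $G_\pm(z)$ lies in a disc with a positive centre, and the ratio of the
radius to the centre is $|\eta_w(z)|$. We also have
$|\ph^*|^2=R_{n+1}/(1-|B|^2)$ and $|1-B|^2+|1+B|^2\asymp1$. Together with
\eqref{eq:R}, this shows that, for $N/n\le t\le1$ and $|z|\le1-t$,
\begin{equation}\label{eq:sector}
  |\arg G_\pm(z)|\le\frac{\pi\ga}2+C\re^{-nt},\qquad
  |\ph_n^*(z)|^2\asymp|G_+(z)|+|G_-(z)| .
\end{equation}

\begin{lemma}\label{lem:scale}
If $4N/n\le s_1\le s_2\le1$ and $\zeta\in\bT$, then
\[
  |\ph_n^*((1-s_1)\zeta)|^2\le C(s_2/s_1)^\ga\,|\ph_n^*((1-s_2)\zeta)|^2 .
\]
\end{lemma}

\begin{proof}
Let $|z|=1-s$ with $s\ge4N/n$. Put $t=(Ns/n)^{1/2}\in[N/n,s/2]$ and $r=1-t$. By
\eqref{eq:sector}, $\log G_\pm$ maps the disc of radius $r$ into the strip
$|\Im|\le\pi\ga'/2$, where $\ga'=\ga+C(ns)^{-1/2}$. The Schwarz lemma gives
\[
  \Bigl|\frac{G_\pm'(z)}{G_\pm(z)}\Bigr|\le\frac{2\ga'r}{r^2-|z|^2}
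  \le\ga'\Bigl(\frac1{s-t}+2\Bigr)\le\frac\ga s+\frac C{s\sqrt{ns}}+C .
\]
The last two terms have bounded integrals over $[4N/n,1]$. It remains to
integrate along the radius and use the second relation in~\eqref{eq:sector}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}{\rm(a), (b)}]
By \eqref{eq:gram}, $|\ph_n|^2\le n+1$ on $\bT$, so we may assume that $n$ is
large. For a polynomial of degree at most $n$, $0<r<1$, and $1\le p\le\infty$,
\begin{equation}\label{eq:BW}
  \|\ph_n^*\|_{L_p(\bT)}\le r^{-n}\|\ph_n^*(r\,\cdot)\|_{L_p(\bT)};
\end{equation}
this follows from the monotonicity of the integral means of the reversed
polynomial. By \eqref{eq:R}, $|\ph_n^*(0)|\le1$. Lemma~\ref{lem:scale} with
$s_1=4N/n$ and $s_2=1$, together with \eqref{eq:BW}, gives (a).

Let $p<2/\ga$. Choose $N'\ge N$, depending on $p$ and $T$, so that
$\frac p2|\arg G_\pm|$ is bounded away from $\pi/2$ in the disc of radius
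$r=1-N'/n$. In that disc $|G_\pm|^{p/2}\lesssim\Re G_\pm^{p/2}$. By the mean
value property,
\[
  \int|G_\pm(r\zeta)|^{p/2}d\omega\lesssim|G_\pm(0)|^{p/2}\lesssim1 .
\]
Now (b) follows from \eqref{eq:sector} and~\eqref{eq:BW}.
\end{proof}

To sum over the degrees we need two more lemmas. Since $\mu\in\sT_k(T)$ for
$k\le n$, Lemma~\ref{lem:scale} applies to each $\ph_k$.

\begin{lemma}\label{lem:count}
Let $4N\le\ell\le n$ and $\Lambda>0$. The number of $k\le n$ such that
$\ell\le k<2\ell$ and $|\ph_k^*(1-4N/\ell)|^2>\Lambda$ is at most
$C\ell\Lambda^{-1/\ga}$.
\end{lemma}

\begin{proof}
Let $C_0$ be the constant of Lemma~\ref{lem:scale}. We may assume that
$\Lambda\ge2C_0$. Put $s_1=4N/\ell$ and define $s_2$ by
$2C_0(s_2/s_1)^\ga=\Lambda$. If $s_2>1$, there are no such $k$, because
$|\ph_k^*(1-s_1)|^2\le C_0s_1^{-\ga}$. Otherwise, each of them satisfies
$|\ph_k^*(1-s_2)|^2>2$. As $R_k\le1$, we then have $|\ph_k(1-s_2)|^2>1$. On the
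other hand, $\sum_{k\le n}|\ph_k(1-s_2)|^2\le1/s_2$ by~\eqref{eq:R}, and
$1/s_2\lesssim\ell\Lambda^{-1/\ga}$.
\end{proof}

\begin{lemma}\label{lem:sol}
Let $y_0,\dots,y_n$ satisfy
\begin{equation}\label{eq:y}
  \rho_ky_{k+1}=y_k-\tau_k\bar y_k,
\end{equation}
and put $Y_\ell=|\Im y_0|^2+\ell^{-1}\sum_{k<\ell,\,k\le n}|y_k|^2$. Then
\begin{gather}
  |y_k|^2\lesssim Y_{2\ell}\,|\ph_k^*(1-4N/\ell)|^2,\qquad
  4N\le\ell\le k<2\ell,\quad k\le n,\label{eq:y1}\\
  \sum_{k=0}^{n-d}\bigl||y_{k+d}|-|y_k|\bigr|\lesssim(nd\,Y_{n+1})^{1/2},
  \qquad 1\le d\le n .\label{eq:y2}
\end{gather}
\end{lemma}

\begin{proof}
For $z=1-s$ with $0<s\le1$, put $a_k=|\ph_k(z)|$ and
$D_k=\ph_k^*(z)\bar y_k-\ph_k(z)y_k$. By \eqref{eq:rec} and \eqref{eq:y},
$D_{k+1}-D_k=s\,\ph_k(z)y_k$. Moreover, $|D_0|\le2|\Im y_0|$ and
$\sum a_k^2\le1/s$. Hence
\begin{equation}\label{eq:D}
  |D_0|+\sum_{j<k}|D_{j+1}-D_j|\le2|\Im y_0|
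  +\Bigl(s\sum_{j<k}|y_j|^2\Bigr)^{1/2}.
\end{equation}
We also have
\begin{equation}\label{eq:Dy}
  (|\ph_k^*(z)|-a_k)|y_k|\le|D_k|\le(|\ph_k^*(z)|+a_k)|y_k| ,
\end{equation}
and $|\ph_k^*(z)|^2-a_k^2=R_k(z)\asymp1$ for $k\ge1/s$. For such $k$ it follows
that $|y_k|\lesssim|D_k||\ph_k^*(z)|$. Taking $s=4N/\ell$, we
obtain~\eqref{eq:y1}.

Now take $s=1/d$, write $Y=Y_{n+1}$, and put $t_k=|D_k|R_k(z)^{-1/2}$ for
$k\ge d$. By \eqref{eq:Dy}, $|t_k-|y_k||\lesssim a_k|y_k|$. The sum of these
differences is therefore $\lesssim(ndY)^{1/2}$. Since $R_k(z)$ is monotone in
$k$ and comparable to~$1$, \eqref{eq:D} shows that the total variation of
$(t_k)$ is $\lesssim(nY/d)^{1/2}$. Thus
$\sum_{k\ge d}|t_{k+d}-t_k|\lesssim(ndY)^{1/2}$. The terms of \eqref{eq:y2}
with $k<d$ obey the same bound by the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}{\rm(c)}]
By rotation, we may take $\zeta=1$. The sequence $y_k=\ph_k^*(1)$ solves
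\eqref{eq:y}, and $Y_\ell\le1$ by~\eqref{eq:gram}. The terms with $k<4N$ are
bounded. For the others, combine \eqref{eq:y1} with Lemma~\ref{lem:count} and
sum over $\ell=4N\cdot2^j\le n$.
\end{proof}

\section{Stability of the inverse spectral problem}\label{sec:stab}

Multiplying $S$ by a positive constant only rescales the diagonal entries of
$K$. We may therefore assume that $m=1$ and $M=T$ when proving bounds for real
data.

Let $L$ be a power of two. Denote by $S_L$ and $\sV_L$ the compressions of $S$
and $\sV$ to the step functions with steps of length $1/L$, which we identify
with vectors in $\mathbb C^L$. Then $S_L$ is a Toeplitz matrix $\mT=\mT_{L-1}$
with $1\le\mT\le T$, and hence it comes from a measure in $\sT_{L-1}(T)$. For
data $w\in\fW(1,T)$, it comes from the weight
\[
  \sum_{j\in\mathbb Z}w\bigl(L(\theta/2+\pi j)\bigr)
  \frac{\sin^2(\theta/2)}{(\theta/2+\pi j)^2},\qquad \zeta=\re^{\ri\theta}.
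\]
This is a convex combination of values of $w$, so it belongs to $\sW(T)$.
Related periodic approximations are used in~\cite{PZ,BG}.

Define $g_L$ and $K_L(x)$, for $x\in L^{-1}\mathbb Z\cap[0,1]$, by
\eqref{eq:g} and \eqref{eq:K} with $S_L$ and $\sV_L$ in place of $S$
and~$\sV$. Interpolate $K_L$ linearly and put $H_L=K_L'$. Let $E_j$ denote the
averaging over the dyadic intervals of length $2^{-j}$.

\begin{lemma}\label{lem:disc}
We have $\det H_L=1$. For $1\le p<1/\ga$ there is $\sigma>0$ such that
\[
  \|H_L\|_{L_p}\le C,\qquad\|H_L-E_jH_L\|_{L_p}\le C2^{-\sigma j}
\]
for all $L$, all $j\ge0$, and all data in~$\fK$.
\end{lemma}

\begin{proof}
We have $\sV_L=\mV/L$, where $\mV$ is the lower triangular Toeplitz matrix with
first column $(\frac12,1,\dots,1)$. Let $\mF$ be the lower triangular Toeplitz
matrix with first column $(c_0,2c_1,\dots,2c_{L-1})$. These two matrices
commute, $\mV+\mV^*=\one\one^{\mathrm t}$, and $\mF+\mF^*=2\mT$. Hence
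\[
  2(\mV\mT+\mT\mV^*)=\mF\one\one^{\mathrm t}+\one\one^{\mathrm t}\mF^* ,
\]
and \eqref{eq:g} gives $g_L=\mF\one+\ri c\one$ with a real constant~$c$.

By \eqref{eq:g}, the mean square of the entries of $g_L$ is bounded. The same
argument applies to every leading section of $\mT$. Thus for each $\ell\le L$
there is a real $c^{(\ell)}$ such that the first $\ell$ entries of
$g_L-\ri c^{(\ell)}\one$ have bounded mean square. We can take $c^{(L)}=0$, and
necessarily $|c^{(\ell)}-c^{(2\ell)}|\le C$. For dyadic $\ell\le L$, it follows
that
\begin{equation}\label{eq:log}
  \frac1\ell\sum_{k<\ell}|(g_L)_k|^2\lesssim\log^2(2L/\ell).
\end{equation}

Fix $\xi\in\bR^2$ with $|\xi|\le2$. Put $g=\xi_1\one+\ri\xi_2g_L$ and
$y_k=(g,\ph_k)$. By \eqref{eq:gram}, $(H_L\xi,\xi)=|y_k|^2$ on the $k$th step.
The polynomial of the second kind $\psi_k^*$ is the Taylor polynomial of degree
$k$ of $(c_0+2\sum_{j\ge1}c_jz^j)\ph_k^*$, and these polynomials satisfy
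\eqref{eq:rec} with $-\tau_k$ in place of $\tau_k$ \cite[Sect.~3.2]{Si}. Since
$(\one,\ph_k)=\ph_k^*(1)$ and $(\mF\one,\ph_k)=\psi_k^*(1)$, we get
\[
  y_k=(\xi_1-c\xi_2)\ph_k^*(1)+\ri\xi_2\psi_k^*(1).
\]
Therefore $(y_k)$ solves \eqref{eq:y}, and $\Im y_0=\xi_2\sqrt{c_0}$. The
real-linear maps $\xi\mapsto y_0$ and $y_k\mapsto y_{k+1}$ have
determinant~$1$, so $\det H_L=1$.

By \eqref{eq:gram} and \eqref{eq:log}, $Y_\ell\lesssim\log^2(2L/\ell)$ for dyadic
$\ell\le L$. In particular, $|y_k|^2\lesssim\log^2(2L)$ for $k<8N$. Fix
$p_1\in(p,1/\ga)$. By \eqref{eq:y1} and Lemma~\ref{lem:count},
\[
  \frac1L\sum_{k<L}|y_k|^{2p_1}\lesssim
  \sum_{\ell\le L,\ \ell\text{ dyadic}}\frac\ell L\log^{2p_1}(2L/\ell)
  \lesssim1 .
\]
Regard $|y|$ as a step function on $(0,1)$. By \eqref{eq:y2}, its increments
over the distance $d/L$ have $L_1$-norm $\lesssim(d/L)^{1/2}$. Interpolating
with the $L_{2p_1}$-bound, we see that their $L_{2p}$-norm is
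$\lesssim(d/L)^\sigma$ for some $\sigma>0$. By H\"older's inequality, the
increments of $|y|^2$ obey the same bound in $L_p$. Jensen's inequality then
gives $\||y|^2-E_j|y|^2\|_{L_p}\lesssim2^{-\sigma j}$. Polarization in $\xi$
completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}{\rm(a), (b)}]
As $L\to\infty$, we have $S_L\to S$ and $\sV_L\to\sV$ strongly, and the same
holds for the adjoints. Hence $g_L\to g_S$ in $L_2$. Since $S\ge1$, the
Galerkin method converges, and $K_L(x)\to K(x)$ at every dyadic point~$x$. Thus
$E_jH_L$ tends to the step function $H^{(j)}$ formed by the difference
quotients of $K$ over the dyadic intervals of length $2^{-j}$. By
Lemma~\ref{lem:disc},
\begin{equation}\label{eq:Delta}
  \|\Delta_j\|_{L_p}\le C2^{-\sigma j},\qquad\Delta_j:=H^{(j+1)}-H^{(j)} .
\end{equation}
Therefore $H^{(j)}$ converges in $L_p$ to a function $H$, and $H_L\to H$ in
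$L_p$ as well. The identity $K(x)=\int_0^xH$ holds at the dyadic points, and by
monotonicity it holds everywhere. A subsequence of $H_L$ converges a.e., so (a)
follows from Lemma~\ref{lem:disc} and Theorem~\ref{thm:poly}(c).

We prove (b) for $\fK=\fS(m,M)$. The proof for $\fW(m,M)$ is the same, with $w$
as the variable. The function $g_S$ is linear in $S$. Put $g_1(S)=\one$ and
$g_2(S)=\ri g_S$. The formula
\[
  K_{ik}(x)=\tfrac12\bigl(S_x^{-1}g_i(S),g_k(S^*)\bigr)
  +\tfrac12\bigl(S_x^{-1}g_k(S),g_i(S^*)\bigr)
\]
extends $K(x)$ holomorphically to the convolution operators with $\Re S>m/2$
and $\|S\|<2M$, and this extension is bounded uniformly in~$x$. Hence each
$\Delta_j$ is a holomorphic $L_p$-valued function on that set, and
$\|\Delta_j\|_{L_p}\le C2^j$.

Choose $\delta<m/4$ so small that $p<1/\ga_\op\bigl((M+2\delta)/(m-2\delta)\bigr)$.
Let $S=S'+\ri S''$ with self-adjoint $S'$ and $S''\ne0$, and let the distance
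from $S$ to $\fK$ be less than $\delta t_0$, where $t_0\in(0,1)$. Consider
$\Delta_j$ on the disc
\[
  S'+\zeta\,\delta S''/\|S''\|,\qquad|\zeta|\le1 .
\]
The operator $S$ corresponds to $\zeta=\ri t$ with $0<t<t_0$. For real $\zeta$
we are in $\fS(m-2\delta,M+2\delta)$, where \eqref{eq:Delta} holds. The
function $\log\|\Delta_j\|_{L_p}$ is subharmonic in $\zeta$. In the upper
half-disc, the harmonic measure of the diameter seen from $\ri t$ tends to $1$
as $t\to0$. If $t_0$ is small enough in terms of $\sigma$, the two-constants
theorem gives
\[
  \|\Delta_j(S)\|_{L_p}\le C2^{-\sigma j/2}.
\]
For $S''=0$ this is already known. The series $H^{(0)}+\sum_j\Delta_j$
therefore converges uniformly on the $\delta t_0$-neighbourhood of $\fK$, and
its sum is a bounded holomorphic extension of~$H$. Cauchy's inequality bounds
the derivative on $\fK$. As $\fK$ is convex, Lipschitz continuity follows.
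\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:seq}]
Let $d$ be the supremum in the statement. It suffices to show that
$\|S-\tilde S\|\le Cd$, and this is clear if $d>1$. Put
$F(\la)=\int_0^1f(t)\re^{\ri\la(2t-1)}dt$, so that
$(Sf,f)=\sum\alpha_n|F(\la_n)|^2$. Differentiation of $F$ multiplies $f$ by
$\ri(2t-1)$. Hence $\sum\alpha_n|F^{(k)}(\la_n)|^2\le M\|f\|^2$ for all $k$, and
Taylor's formula gives
\[
  \sum\alpha_n|F(\tilde\la_n)-F(\la_n)|^2\le M(\re^d-1)^2\|f\|^2 .
\]
Together with $\re^{-d}\le\tilde\alpha_n/\alpha_n\le\re^d$, this yields the
required bound for $d\le1$.
\end{proof}

\section{Sharpness of the exponents}\label{sec:sharp}

\begin{lemma}\label{lem:low}
Let $0<\kappa<1$. For each $n$, let $\mT_n$ be a real Toeplitz matrix whose
spectrum lies in a fixed compact subset of $(0,\infty)$. Suppose that,
uniformly in $0\le k\le n$,
\begin{equation}\label{eq:ck}
  c_k=\delta_{k0}-\frac{\kappa}{\pi(n+1-k)}
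  +O\Bigl(\frac1n+\frac1{(n+1-k)^2}\Bigr).
\end{equation}
Then $\log\ph_n(1)^2=\bigl(\frac2\pi\arcsin\kappa+o(1)\bigr)\log n$.
\end{lemma}

\begin{proof}
Let $\mJ$ reverse the order of coordinates; it commutes with every real
symmetric Toeplitz matrix. For $k\le n$, let $d_k^\pm$ be the determinants of the
section $\mT_k$ on the two eigenspaces of $\mJ$. Put
$\Sigma_k=\log(d_k^+/d_k^-)=\tr(\mJ\log\mT_k)$, and let $d_{-1}^\pm=1$. Denote by
$\Phi_k$ the monic orthogonal polynomials. The component of $1\pm\zeta^k$
orthogonal to $\zeta\sP_{k-2}$ is $\Phi_{k-1}^*\pm\zeta\Phi_{k-1}$, whence
\[
  d_k^\pm=d_{k-2}^\pm\,\|\Phi_{k-1}\|^2(1\pm\tau_{k-1}),\qquad k\ge1 .
\]
By \eqref{eq:rec}, $\ph_n(1)^2=c_0^{-1}\prod_{k<n}(1-\tau_k)/(1+\tau_k)$. Since
$\Sigma_0=\log c_0$, we obtain
\begin{equation}\label{eq:Sigma}
  \log\ph_n(1)^2=-\Sigma_n-\Sigma_{n-1}.
\end{equation}

Let $\mT$ be $\mT_n$ or $\mT_{n-1}$, and let $r$ be the integer part of half its
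size. Let $\mH_r=\bigl(1/(\pi(i+j+1))\bigr)_{i,j=0}^{r-1}$ be the Hilbert
matrix. Write $\mT=I+\mA+\mE$. Here $\mA$ vanishes outside the two off-diagonal
corner blocks of size $r$, and in these blocks it equals $-\kappa\mH_r$, with
the indices counted from the corner. Both $\mA$ and $\mE$ commute with $\mJ$,
and $\|\mA\|\le\kappa$. Let $\|\cdot\|_2$ be the Hilbert--Schmidt norm. By
\eqref{eq:ck},
\[
  \|\mE\|_2=O(1),\qquad\tr(\mJ\mE)=O(1),\qquad\|\mA\|_2=O(\sqrt{\log n}).
\]
The matrices $X_s=I+\mA+s\mE$, $0\le s\le1$, are convex combinations of $I+\mA$
and $\mT$, so their inverses are uniformly bounded. Therefore
\[
  \frac d{ds}\tr(\mJ\log X_s)
  =\tr(\mJ\mE)-\tr\bigl(\mJ X_s^{-1}(\mA+s\mE)\mE\bigr)=O(\sqrt{\log n}).
\]
On the eigenspaces of $\mJ$, the matrix $\mA$ acts as $\mp\kappa\mH_r$, apart
from a possible zero block of size one. By Lemma~\ref{lem:hilb},
\begin{align*}
  \tr(\mJ\log\mT)&=\log\frac{\det(I-\kappa\mH_r)}{\det(I+\kappa\mH_r)}
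  +O(\sqrt{\log n})\\
  &=-\Bigl(\frac{\arcsin\kappa}\pi+o(1)\Bigr)\log n .
\end{align*}
The claim follows from~\eqref{eq:Sigma}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}{\rm(d)}]
For the class $\sT_n(T)$, take $\kappa=(T-1)/(T+1)$. Let $c_0=1$, $c_k=0$ for
$0<k\le n/2$, and $c_k=-\kappa/(\pi(n+1-k))$ for $n/2<k\le n$. The matrix
$\mT_n-I$ consists of two off-diagonal blocks, which are dominated entrywise by
$\kappa$ times a Hilbert matrix. Hence $1-\kappa\le\mT_n\le1+\kappa$, and
$\mT_n/(1-\kappa)$ comes from a measure in $\sT_n(T)$. Lemma~\ref{lem:low} gives
the lower bound.

For the class $\sW(T)$, let $W$ be the $2\pi$-periodic function that equals $T$
for $|t|<\beta$ and $1$ for $\beta\le|t|\le\pi$. Then
$W(t)=W_0\bigl(1+2\sum_{j\ge1}\kappa_j\cos jt\bigr)$, where $\kappa_j=O(1/j)$
and, by~\eqref{eq:beta},
\[
  \kappa_1=\frac{(T-1)\sin\beta}{\pi+(T-1)\beta}=\cos\beta .
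\]
Put $\nu=n+\frac12$ and
\[
  w(\re^{\ri\theta})=W(\nu|\theta|+\pi/2),\qquad|\theta|\le\pi .
\]
For even $j$, the $j$th harmonic of $W$ gives $\pm\cos j\nu\theta$, which does
not affect the moments $c_0,\dots,c_n$. For odd $j$, it gives
$\pm\sin j\nu|\theta|$, with the minus sign for $j=1$. In this case
\[
  \frac2\pi\int_0^\pi\sin j\nu\theta\,\cos k\theta\,d\theta
  =\frac1\pi\Bigl(\frac1{j\nu-k}+\frac1{j\nu+k}\Bigr).
\]
The terms with $j\ge3$ contribute $O(1/n)$ in total. Thus the moments of
$w/W_0$ satisfy \eqref{eq:ck} with $\kappa=\cos\beta$, and Lemma~\ref{lem:low}
applies again.

In both cases $|\ph_n(1)|=n^{\ga/2+o(1)}$, which matches the upper bound (a). By
Nikolskii's inequality, $\|\ph_n\|_{L_p}\ge n^{\ga/2-1/p-o(1)}$, and this tends
to infinity if $p>2/\ga$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}{\rm(c)}]
Let $m=1$, take one of the matrices $\mT_n$ just constructed, and put $L=n+1$.
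Identify $L_2(0,1)$ with $\mathbb C^L\otimes L_2(0,1/L)$. Then
$S=\mT_n\otimes I$ is a convolution operator in $\fS(1,T)$. In the second
example it corresponds to the density $w(\re^{2\ri\la/L})\in\fW(1,T)$. For
$x=(k+t)/L$ with $0\le t\le1$, the operator $S_x$ splits into copies of $\mT_k$
and $\mT_{k-1}$, and \eqref{eq:gram} gives
\[
  K_{11}(x)=\frac1L\Bigl(\sum_{j<k}|\ph_j(1)|^2+t|\ph_k(1)|^2\Bigr).
\]
Hence $H_{11}=|\ph_n(1)|^2$ on the last step, and
$\|H_{11}\|_{L_p}^p\ge n^{\ga p-1-o(1)}$. This is unbounded for $p>1/\ga$.
\end{proof}

\appendix

\section{Determinants of Hilbert matrices}

The following formula is known \cite{Wi,FG}. We include the short proof.

\begin{lemma}\label{lem:hilb}
For $0<\kappa<1$, as $r\to\infty$,
\[
  \log\frac{\det(I+\kappa\mH_r)}{\det(I-\kappa\mH_r)}
  =\Bigl(\frac{\arcsin\kappa}\pi+o(1)\Bigr)\log r .
\]
\end{lemma}

\begin{proof}
We claim that, for each integer $j\ge1$,
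\begin{equation}\label{eq:tr}
  \lim_{r\to\infty}\frac{\tr\mH_r^j}{\log r}
  =\frac1{2\pi}\int_\bR\sech^j(\pi s)\,ds .
\end{equation}
For $j=1$ this is immediate. For $j\ge2$, regard $\mH_r$ as an integral operator
with a step kernel in $L_2(0,r)$. It differs from the operator with kernel
$1/(\pi(x+y+1))$ by an operator of bounded Hilbert--Schmidt norm. This changes
the trace of the $j$th power by $O(\sqrt{\log r})$. The substitution
$x+\frac12=\re^t$ turns the new operator into the convolution with
$1/(2\pi\cosh(t/2))$ on an interval of length $\log(2r+1)$. This kernel is
positive and integrable, and its Fourier transform is $\sech\pi s$. The trace
of the $j$th power, divided by the length of the interval, tends to the value
at $0$ of the $j$-fold convolution of the kernel. This proves~\eqref{eq:tr}.

By Hilbert's inequality, $0\le\mH_r\le I$. Hence
$\tr\mH_r^j\le\tr\mH_r=O(\log r)$, and we may sum \eqref{eq:tr} over the power
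series of the logarithm. The limit of the left-hand side of the lemma, divided
by $\log r$, is thus
\[
  \frac1{2\pi}\int_\bR\log\frac{1+\kappa\sech\pi s}{1-\kappa\sech\pi s}\,ds .
\]
This expression vanishes at $\kappa=0$, and its derivative in $\kappa$ equals
$1/(\pi\sqrt{1-\kappa^2})$.
\end{proof}

\end{document}
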